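# Great expectations for Pfaffian closures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over a polynomially bounded o-minimal structure, non-oscillatory solutions of definable differential equations are exponentially bounded, and so is the Pfaffian closure. We determine for which other o-minimal expansions of the real field the first statement holds: exactly those that define no pseudolimit of the sequence $x^{-2}+(x\log x)^{-2}+\cdots$. This property passes to the Pfaffian closure, which is therefore exponentially bounded. Exponential boundedness alone does not pass to the Pfaffian closure: we construct a levelled o-minimal structure that loses it when one antiderivative is adjoined. Both proofs compare rates of pseudoconvergence, following Gehret's yardstick argument.

**Contents.** 1. Introduction. 2. Cuts and their rates. 3. The yardstick argument. 4. Hardy fields. 5. Rolle leaves. 6. The dividing line. 7. A sum of iterated logarithms. 8. Independence of jets. 9. Regular zeros. 10. One antiderivative too many.

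## 1. Introduction

Let $\mathcal R$ be an o-minimal expansion of the real field, and take a system
$$y'=G(t,y)\tag{$*$}$$
with $G:\mathbb R^{1+l}\to\mathbb R^l$ definable. A solution on a half-line is *non-oscillatory* if, for each definable set, $(t,y(t))$ eventually stays inside it or eventually stays outside it. One expects such a solution to be *exponentially bounded*, that is, eventually bounded by an iterate of $\exp$. A structure is called exponentially bounded if all its unary definable functions are.

Speissegger [Sp] showed that $\mathcal R$ has an o-minimal expansion $\mathcal P(\mathcal R)$, its *Pfaffian closure*, which is closed under solving Pfaffian equations and in particular under taking antiderivatives. There are two basic questions about growth.

- (I) For which $\mathcal R$ are all non-oscillatory solutions of all systems $(*)$ exponentially bounded?
- (II) If $\mathcal R$ is exponentially bounded, is $\mathcal P(\mathcal R)$?

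Lion, Miller and Speissegger [LMS] obtained exponential bounds in both situations for polynomially bounded $\mathcal R$. They showed that $\mathcal P(\mathcal R)$ is then *levelled* in the sense of [MM]: each definable $f\to+\infty$ satisfies $\log_m f\sim\log_n x$ for some $m,n$. Every other o-minimal $\mathcal R$ defines $\exp$ [Mi]. Miller and Speissegger [MS] studied Pfaffian equations over such structures in connection with asymptotic integration. The survey [Ed] reports a positive answer to (II), but we know of no published proof.

We answer both questions. Put $\ell_n=\log_n x$, $\gamma_n=1/(\ell_0\cdots\ell_n)$ and $\omega_n=\gamma_0^2+\cdots+\gamma_n^2$. Call $\mathcal R$ **ω-free** if no definable germ $w$ satisfies $w-\omega_n=O(\gamma_n^2)$ for all $n$. Theorem 6.1 says that *the answer to (I) is: exactly the ω-free structures*. It also says that *if $\mathcal R$ is ω-free, then $\mathcal P(\mathcal R)$ is ω-free and exponentially bounded*. Theorem 10.1 says that *the answer to (II) is no, even for levelled $\mathcal R$*.

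The method comes from Gehret [Ge]. A *gap* is a germ that behaves like $1/(\ell_0\ell_1\ell_2\cdots)$, and integrating it destroys exponential bounds. Gehret keeps gaps out of Liouville extensions by showing that rational functions barely change the rate of a pseudoconvergence. An extension generated at one rate then cannot contain a pseudolimit of an incompatible rate. We carry this out for arbitrary definable functions. The notion of ω-freeness, and its preservation under differentially algebraic extensions, are due to Aschenbrenner, van den Dries and van der Hoeven [ADH, §§11.7, 13.6]. Proposition 4.2 is an o-minimal counterpart of that theorem.

In §2 we define the rate of a cut, and in §3 we show that definable functions preserve it. We apply this to Hardy fields in §4 and to Rolle leaves in §5, and we answer (I) in §6.

The counterexample occupies §§7–10. Its Pfaffian closure must be transexponential, so its o-minimality cannot be obtained from [LMS], and we prove it directly. The closest work in that direction is Padgett's Hardy field of transexponential terms [Pa] and Fu's conditional o-minimality theorem [Fu]. In §7 we introduce the function to be adjoined, and in §8 we compare rates again to show that its jets are independent. In §9 we turn this into an inequality for systems of equations. That step draws on Ax's differential forms [Ax], Wilkie's valuation inequality [W1] and Le Gal's transcendental multijets [LG]. We answer (II) in §10.

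### 1.1. Conventions

The letters $k,m,n$ denote natural numbers. Structures have constants for all reals. In an elementary extension, $v$ is the valuation whose ring consists of the finite elements, and $\Gamma_K=v(K^\times)$. We write $a\preccurlyeq b$, $a\prec b$, $a\asymp b$, $a\sim b$ for $va\ge vb$, $va>vb$, $va=vb$, $a-b\prec b$. For germs at $+\infty$, the symbols $\preccurlyeq$ and $\prec$ mean $O$ and $o$.

In an o-minimal structure, $K\langle X\rangle$ is the definable closure of $K\cup X$. *Rank* and *independence* refer to this closure operation. Let $K$ be an elementary substructure, $y\notin K$, and $f$ a $K$-definable function. Relations such as $f(y)\preccurlyeq a$, with $a\in K$, depend only on the cut of $y$ over $K$. If $f(y)\notin K$, then $f$ is a $C^2$ diffeomorphism from the realizations of that cut onto the realizations of the cut of $f(y)$.

## 2. Cuts and their rates

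*In this section $\mathcal U$ is an $\aleph_1$-saturated elementary extension of an o-minimal expansion of the real field. The elements $s_0,s_1,\ldots$ are positive infinite, with $s_{n+1}^m\prec s_n$ for all $m,n$, and $K$ is an elementary substructure containing them.*

Put
$$\gamma_n=\frac1{s_0\cdots s_n},\qquad \lambda_n=\sum_{k\le n}\gamma_k,\qquad \omega_n=\sum_{k\le n}\gamma_k^2,\qquad V=\{a\in\mathcal U: a\preccurlyeq s_n\text{ for all }n\}.$$
Then $V$ is a convex subring. We call $\gamma>0$ a **gap**, $z$ a **λ-limit**, and $w$ an **ω-limit** if, respectively,
$$\gamma_n/s_n\preccurlyeq\gamma\preccurlyeq\gamma_n,\qquad z-\lambda_n\preccurlyeq\gamma_n,\qquad w-\omega_n\preccurlyeq\gamma_n^2\qquad\text{for all }n.$$
Gaps exist by saturation. Let $\gamma$ be any gap.

**Lemma 2.1.** *The gaps are the positive elements of $\gamma V^\times$. For $k\ge1$, we have $a\in\gamma^kV$ iff $a\preccurlyeq\gamma_n^k$ for all $n$.*

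*Proof.* A quotient of gaps is $\preccurlyeq s_n$ for all $n$. If $u\in V^\times$, then $\gamma_n/s_{n+1}^3\preccurlyeq u\gamma\preccurlyeq s_{n+1}\gamma_{n+1}=\gamma_n$. For the second statement, use $\gamma_{n+1}^k/\gamma^k\preccurlyeq s_{n+1}^k\prec s_n$ and $\gamma^ks_{n+1}\preccurlyeq\gamma_n^k$. ∎

**Definition 2.2.** Let $k\ge1$. An element $y$ has **rate $k$ over $K$** if for each $n$ there is $a_n\in K$ with $y-a_n\preccurlyeq\gamma_n^k$, but $y+\gamma^kV$ does not meet $K$.

If $K$ has no λ-limit, then every λ-limit has rate $1$ over $K$. If $K$ has no ω-limit, then every ω-limit has rate $2$ over $K$.

**Lemma 2.3.** *Suppose $y$ has rate $k$ over $K$. Then the realizations of its cut form the set $y+\gamma^kV$. The set $v(y-K)$ lies in $\Gamma_K$, has no largest element, and is mutually cofinal with $\{k\,v\gamma_n:n\in\mathbb N\}$.*

*Proof.* The set $y+\gamma^kV$ is convex and misses $K$. Conversely, each realization $y^*$ satisfies $y^*-a_n\preccurlyeq\gamma_n^k$ for all $n$, so it lies in this set. For $a\in K$ there is $n$ with $y-a\succ\gamma_n^k\succcurlyeq y-a_n$, and then $y-a\sim a_n-a$. ∎

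### 2.1. Jets

Give the polynomial ring $\mathbb Z[1/s_0,1/s_1,\ldots]$ the derivation $\partial$ with $\partial(1/s_n)=-\gamma_n/s_n$. Then $\partial\gamma_n=-\lambda_n\gamma_n$ and $-2\partial\lambda_n-\lambda_n^2=\omega_n$. For a differential indeterminate $Y$, put
$$Q_{k,n}=\gamma_n^{k+2}\,(\gamma_n^{-1}\partial)^k\Big(\frac{Y-\omega_n}{\gamma_n^2}\Big)=\big(\partial+(k+1)\lambda_n\big)\cdots(\partial+2\lambda_n)(Y-\omega_n).$$
For $k\ge1$ we have
$$Q_{k,n}=Y^{(k)}+c_k\lambda_nY^{(k-1)}+\text{terms of lower order},\qquad c_k=2+\cdots+(k+1).$$
A tuple $(w_0,\ldots,w_r)$ is an **ω-jet** if $Q_{k,n}(w_0,\ldots,w_k)\preccurlyeq\gamma_n^{k+2}$ for all $k\le r$ and all $n$.

**Lemma 2.4.** *Let $(w_0,\ldots,w_k)$ be an ω-jet with $k\ge1$ and $w_0,\ldots,w_{k-2}\in K$. Suppose $y=w_{k-1}$ has rate $k+1$ over $K$, and $K\langle y\rangle$ has no λ-limit. Then $w_k$ has rate $k+2$ over $K\langle y\rangle$.*

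*Proof.* The $Q_{k,n}$ supply the required approximations. Suppose $f(y)\in w_k+\gamma^{k+2}V$ with $f$ definable over $K$. Then there are $b_n\in K$ such that
$$f(t)+c_k\lambda_nt+b_n\preccurlyeq\gamma_n^{k+2}$$
for $t=y$. By Lemma 2.3 this also holds for $t=y+\gamma^{k+1}$. For $n\ge1$, the mean value theorem gives $\xi$ between these points with
$$f'(\xi)+c_k\lambda_n\preccurlyeq\gamma_n^{k+2}/\gamma^{k+1}\preccurlyeq\gamma_ns_{n+1}^{2k+2}\prec\gamma_{n-1}.$$
Since $\xi$ realizes the cut of $y$, the outer estimate holds at $y$. Thus $-f'(y)/c_k$ is a λ-limit in $K\langle y\rangle$, a contradiction. ∎

## 3. The yardstick argument

*We keep the setting of §2, and assume that $\exp$ is definable and $s_{n+1}=\log s_n$.*

Call $K$ **gapless** if it contains no gap and every element of $K\cap V$ is finite. The following is our version of the yardstick proposition of [Ge, §6].

**Proposition 3.1.** *Suppose $K$ is gapless and $y$ has rate $k$ over $K$. Then $K\langle y\rangle$ is gapless, and none of its elements has a rate other than $k$ over $K$.*

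The proof follows two lemmas. The first is a special case of Freni's results on weakly immediate types [Fr]; we give a direct argument.

**Lemma 3.2.** *Under these hypotheses, every element of $K\langle y\rangle\cap V$ is finite.*

*Proof.* Suppose $z\in K\langle y\rangle\cap V$ is positive infinite. It lies below all positive infinite elements of $K$. By exchange, $y=F(z)$ with $F$ definable over $K$. After changing the sign of $y$ if necessary, choose $N\in\mathbb N$ and a positive infinite $b\in K$ such that on $[N,b]$ the function $F$ is $C^2$, $F'>0$, and $F''+F'$ has constant sign.

The $F(n)$ are cofinal among the elements of $K$ below $y$. Since $v(y-K)\subseteq\Gamma_K$ has no largest element, every approximation to $y$ can be improved from below. Hence
$$\text{for each }a\in K,\qquad y-F(n)\prec y-a\quad\text{for large }n.\tag{3.1}$$

If $F''+F'\ge0$, then $e^tF'(t)$ increases. The mean value theorem gives $F(n)-F(N)\preccurlyeq F(n+1)-F(n)\le y-F(n)$. This contradicts (3.1) for $a=F(N)$.

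Otherwise $F+F'$ and $F'$ decrease, and
$$0<F(b)-y\le F(b)-F(n+1)\le F'(n+1)\le F(n+1)-F(n)\le y-F(n).$$
This contradicts (3.1) for $a=F(b)$. ∎

The second lemma takes the place of Gehret's rational Kaplansky lemma.

**Lemma 3.3.** *If a definable $f$ is a $C^1$ diffeomorphism from $y+aV$ onto $f(y)+bV$, where $a,b\ne0$, then $f'(\xi)\in(b/a)V^\times$ for some $\xi\in y+aV$.*

*Proof.* Put $h=|af'/b|$. The mean value theorem, applied to $f$ and to $f^{-1}$, gives $\xi_1,\xi_2$ with $h(\xi_1)\in V$ and $1/h(\xi_2)\in V$. If neither is a unit, then $h(\xi_1)<1<h(\xi_2)$, so $h$ takes the value $1$. ∎

*Proof of Proposition 3.1.* Suppose $K\langle y\rangle$ contains a gap $\gamma$, and put $u=-\log\gamma$. The realizations of the cut of $\gamma$ over $K$ are exactly the gaps. The logarithm maps the positive units of $V$ onto $V$. So the realizations of the cut of $u$ form the set $u+V$.

By exchange, $y=F(u)$ with $F$ definable over $K$, and $F$ maps $u+V$ monotonically onto $y+\gamma^kV$. By Lemma 3.3, $F'(t)e^{kt}\in V^\times$ for some $t\in u+V$, and hence for $t=u$. By Lemma 3.2, $F'(u)e^{ku}$ is finite. Thus $|F'(t)|\le Ce^{-kt}$ on $u+V$ for some real $C>0$. It follows that $|F(t)-y|\le C\gamma^k$ for all $t\ge u$ in $u+V$. But $F$ takes one of the values $y\pm2C\gamma^k$ at such a $t$. This contradiction shows that $K\langle y\rangle$ is gapless.

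Now suppose $f(y)$ has rate $k'\ne k$ over $K$. By Lemmas 2.1, 2.3 and 3.3, $|f'(\xi)|^{1/(k'-k)}$ is a gap for some realization $\xi$ of the cut of $y$. It is then a gap for $\xi=y$ too, which is impossible. ∎

**Corollary 3.4.** *If $K$ is gapless and has no λ-limit and no ω-limit, then every ω-jet is independent over $K$.*

*Proof.* Put $K_k=K\langle w_0,\ldots,w_{k-1}\rangle$. Proposition 3.1 and Lemma 2.4 show inductively that $K_k$ is gapless and has no λ-limit, and that $w_k$ has rate $k+2$ over $K_k$. In particular $w_k\notin K_k$. ∎

## 4. Hardy fields

*In this section $\mathcal R$ is o-minimal and defines $\exp$, and $s_n=\ell_n$.*

An **$\mathcal R$-Hardy field** is a Hardy field that contains $x$ and is closed under all definable functions. It is an elementary extension of $\mathcal R$, so §§2–3 apply to it. The smallest one is the field $\mathbb R\langle x\rangle$ of definable germs. We use four standard observations.

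1. If $y$ is a non-oscillatory tuple of germs, then the germs $f(x,y)$ with $f$ definable form an elementary extension $\mathbb R\langle x,y\rangle$ of $\mathcal R$. If $z-a$ has eventually constant sign for each $a$ in this field, then $(y,z)$ is non-oscillatory, by cell decomposition.
2. By $C^1$ cell decomposition, the $\mathcal R$-Hardy fields of finite rank are exactly the fields $\mathbb R\langle x,y\rangle$ with $y$ a non-oscillatory solution of a system $(*)$.
3. If $H$ is such a field and $z'\in H$, then $z$ lies in another such field. Indeed, $z-a$ is eventually monotone for every $a\in H$.
4. If $H$ is such a field and $f\in H$ tends to $+\infty$, then $H\circ f^{-1}$ is such a field, and it contains $f^{-1}$.

Call a germ $L\to+\infty$ **translogarithmic** if $L\prec\ell_n$ for all $n$. By (2) and (4), all non-oscillatory solutions of systems $(*)$ are exponentially bounded iff no $\mathcal R$-Hardy field of finite rank contains a translogarithmic germ.

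**Lemma 4.1.** *In an $\mathcal R$-Hardy field:*

1. *if $L$ is translogarithmic, then $L'$ is a gap;*
2. *if $\gamma$ is a gap, then $-\gamma'/\gamma$ is a λ-limit;*
3. *if $z$ is a λ-limit, then $-2z'-z^2$ is an ω-limit;*
4. *if $w$ is an ω-limit, then $(w,w',\ldots,w^{(r)})$ is an ω-jet for every $r$.*

*Proof.* We use l'Hôpital's rule and $\ell_{n+1}'=\gamma_n$. For (1), differentiate $1/\ell_n\prec L\prec\ell_{n+1}$. For (2), differentiate $\log(\gamma/\gamma_n)\preccurlyeq\ell_{n+1}$. Next, $u\preccurlyeq1$ implies $u'/\gamma_n\preccurlyeq1$, which gives (4). For (3), write $z=\lambda_n+\gamma_nu$ with $u\preccurlyeq1$. Then $-2z'-z^2=\omega_n-2\gamma_nu'-\gamma_n^2u^2$. ∎

**Proposition 4.2.** *If $\mathcal R$ is ω-free, then no $\mathcal R$-Hardy field of finite rank contains an ω-limit or a translogarithmic germ.*

*Proof.* By Lemma 4.1, the field $\mathbb R\langle x\rangle$ satisfies the hypotheses of Corollary 3.4. So an $\mathcal R$-Hardy field with an ω-limit has infinite rank. A translogarithmic germ yields an ω-limit by Lemma 4.1. ∎

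**Proposition 4.3.** *If $\mathcal R$ is not ω-free, then some $\mathcal R$-Hardy field of finite rank contains a translogarithmic germ.*

*Proof.* It suffices to find such a field containing a gap $\gamma$. Indeed, if $\int\gamma$ diverges, then it is translogarithmic, and otherwise $1/\int_x^\infty\gamma$ is.

Put $K=\mathbb R\langle x\rangle$. If $K$ has a λ-limit $z$, then $\exp(-\int z)=\gamma_n\ell_n^{O(1)}$ for all $n$, so this germ is a gap.

Assume that $K$ has no λ-limit. Then $K$ is gapless by Lemma 4.1. Take an ω-limit $w\in K$ and solutions $y_1,y_2$ of $4y''+wy=0$ with Wronskian $1$. Following [ADH2], put $\gamma=1/(y_1^2+y_2^2)$ and $z=-\gamma'/\gamma$. Then
$$\gamma'=-z\gamma,\qquad -2z'-z^2=w-4\gamma^2.\tag{4.1}$$

Fix $n$, and let a dot denote $d/d\ell_{n+1}$. The functions $\phi_i=\gamma_n^{1/2}y_i$ have Wronskian $1$ for this derivation and satisfy
$$4\ddot\phi+q\phi=0,\qquad q=(w-\omega_n)/\gamma_n^2\sim\ell_{n+1}^{-2}.$$
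As $q\in K$, it eventually decreases, and hence so does $4\dot\phi_i^2+q\phi_i^2$. Thus $\dot\phi_i\preccurlyeq1$ and $\phi_i\preccurlyeq\ell_{n+1}$. For $R=(\phi_1^2+\phi_2^2)^{1/2}=(\gamma_n/\gamma)^{1/2}$ we obtain $\dot R\preccurlyeq1$ and $R\preccurlyeq\ell_{n+1}$, and the Wronskian gives $1\preccurlyeq R$. Therefore
$$\gamma_n/\ell_n\preccurlyeq\gamma\preccurlyeq\gamma_n,\qquad z-\lambda_n=2\gamma_n\dot R/R\preccurlyeq\gamma_n.$$

Since $K$ has no λ-limit, these estimates fix the eventual sign of $z-a$ for every $a\in K$. So $z$ is non-oscillatory and has rate $1$ over $K$. By Proposition 3.1, $K\langle z\rangle$ has no gap. The estimates therefore also fix the eventual sign of $\gamma-a$ for every $a\in K\langle z\rangle$. Thus $(z,\gamma)$ is a non-oscillatory solution of (4.1). ∎

## 5. Rolle leaves

*In this section $\mathcal R$ is as in §4, and $\mathcal R_1$ is its expansion by all Rolle leaves.*

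We need only the following property of a Rolle leaf. It is a closed $C^1$ hypersurface of an $\mathcal R$-definable open set, and its tangent spaces are the kernels of a nowhere vanishing $\mathcal R$-definable $1$-form of class $C^1$. The structure $\mathcal P(\mathcal R)$ is the union of $\mathcal R_1,(\mathcal R_1)_1,\ldots$.

**Fact 5.1** ([Sp], the main theorem and its description of definable sets as $\Lambda^\infty$-sets). *The structure $\mathcal R_1$ is o-minimal. Each subset of $[-1,1]^2$ definable in it is a finite union of sets $\bigcup_i\bigcap_jW_{a(i,j)}$, with $i,j\in\mathbb N$. Here $W\subseteq\mathbb R^k\times\mathbb R^2$ is a finite union of projections of sets $A\cap L_1\cap\cdots\cap L_p$, with $A$ definable in $\mathcal R$ and $L_1,\ldots,L_p$ Rolle leaves. The fibers $W_{a(i,j)}$ are compact and decrease with $j$.*

The next reduction is the one used in [LMS]. We prove it in the generality required here.

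**Proposition 5.2.** *Every germ definable in $\mathcal R_1$ lies in an $\mathcal R$-Hardy field of finite rank.*

*Proof.* Let $X=A\cap L_1\cap\cdots\cap L_p\subseteq\mathbb R^N$, where $L_j$ belongs to the form $\alpha_j$ and all these forms are defined on $A$. Write $(a,t,y)$ for the first $k+2$ coordinates.

*Claim.* There are finitely many $\mathcal R$-definable $C^1$ cells, on whose tangent spaces the forms $\alpha_j,da,dt$ have trivial common kernel, with the following property. If $y$ attains a maximum on a fiber $X_{a,t}$, then it attains it in one of these cells.

We use induction on $\dim A$. Partition $A$ into $C^2$ cells on which every subfamily of $\alpha_j,da,dt,dy$ has constant rank. Let $C$ be a cell on which the common kernel $D$ of $\alpha_j,da,dt$ is nonzero, and identify $C$ definably with $\mathbb R^d$.

Each $C\cap X_{a,t}$ is a closed submanifold of $C$ with tangent spaces $D$. Indeed, a maximal independent subfamily of the forms cuts out such a manifold, and each remaining leaf or level set meets it in a clopen subset, by uniqueness for ordinary differential equations.

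If a maximum is attained in $C$, then $dy$ vanishes on $D$ at one point, hence throughout $C$. So $y$ is constant on each component of $C\cap X_{a,t}$. Counting dimensions gives $c\in\mathbb R^d$ such that $A'=\{z\in C:z-c\perp D_z\}$ has dimension less than $d$. Each component meets $A'$, at a point nearest to $c$. The inductive hypothesis for $A'$ proves the claim.

Now fix $a$, and suppose the maximum $\phi(t)$ exists on an interval. By definable choice in $\mathcal R_1$, it is attained along a curve $z(t)$ that is piecewise $C^1$ and piecewise contained in one of the cells. The conditions $\alpha_j=0$, $da=0$, $dt=1$ determine $z'$ as an $\mathcal R$-definable function of $z$. By $C^1$ cell decomposition the same holds for each higher derivative, off finitely many $t$. Hence there is a closed $\mathcal R$-definable set $Z$ of dimension at most $N$, independent of $a$, such that
$$(t,\phi(t),\ldots,\phi^{(N)}(t))\in Z\quad\text{for all but finitely many }t.\tag{5.1}$$

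Let $f:(0,1)\to(-1,1)$ be definable in $\mathcal R_1$. Apply Fact 5.1 to its graph, and choose one $N$ and one $Z$ for all the sets $X$ involved. By Baire's theorem, every interval has a subinterval on which $f$ is the pointwise limit of functions $\phi_j(t)=\max W_{a_j,t}$. These satisfy (5.1).

By uniform finiteness, we may pass to a subsequence and a smaller interval on which $f$ and all $\phi_j$ are $C^N$ with monotone derivatives. A monotone derivative lies between the left and right difference quotients, so inductively $\phi_j^{(n)}\to f^{(n)}$ for $n\le N$. Thus $f$ satisfies (5.1) on a dense set, and hence off a finite set.

Consequently, as germs at $0^+$, some $f^{(r)}$ lies in $\mathbb R\langle t,f,\ldots,f^{(r-1)}\rangle$. This field is then closed under differentiation. Substituting $t=1/x$ and applying a semialgebraic bijection $(-1,1)\to\mathbb R$ gives the result. ∎

## 6. The dividing line

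**Theorem 6.1.** *Let $\mathcal R$ be an o-minimal expansion of the real exponential field. The following are equivalent:*

1. *$\mathcal R$ is ω-free;*
2. *every non-oscillatory solution of every definable system $(*)$ is exponentially bounded;*
3. *$\mathcal P(\mathcal R)$ is ω-free.*

*When they hold, $\mathcal P(\mathcal R)$ is exponentially bounded.*

*Proof.* Propositions 4.2 and 4.3 give (1)⇔(2). If $\mathcal R$ is ω-free, then so is $\mathcal R_1$, by Propositions 4.2 and 5.2. Iterating gives (1)⇒(3), and the converse is trivial. For the last assertion, apply (1)⇒(2) to $\mathcal P(\mathcal R)$ and the equations $y'=f'(t)$ with $f$ definable. ∎

A polynomially bounded structure is ω-free, since an ω-limit $w$ satisfies $x^2w-1\sim\ell_1^{-2}$. Together with [LMS] and [Mi], the theorem therefore answers (I) for all $\mathcal R$.

**Remark 6.2.** If $\mathcal R$ defines a λ-limit, the proof of Proposition 4.3 shows that $\mathcal P(\mathcal R)$ is not exponentially bounded. We do not determine the growth of $\mathcal P(\mathcal R)$ when $\mathcal R$ defines an ω-limit but no λ-limit.

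## 7. A sum of iterated logarithms

On the half-plane $\operatorname{Re}z>3/2$, let $g(z)=2+\log(z/2)$. This map sends the half-plane into itself, fixes $2$, and satisfies $|g'|\le2/3$. Let $g_n$ be its $n$th iterate, and define the holomorphic functions
$$\Lambda=\sum_{n\ge1}(g_n-2),\qquad \Omega=-2\Lambda''-(\Lambda')^2.$$
We have $|\Lambda|\le3|g-2|$ and $|\Lambda'|\le2$. By Cauchy's estimates, every $\Lambda^{(k+1)}$ and every $\Omega^{(k)}$ is bounded on $[2,\infty)$. Moreover,
$$\Lambda=g-2+\Lambda\circ g,\qquad \Lambda'=\frac{1+\Lambda'\circ g}{z},\qquad \Omega=\frac{1+\Omega\circ g}{z^2}.\tag{7.1}$$
Let $\mathbb R_{\rm an}$ be the real field with all restricted analytic functions, and put
$$\mathcal R_\Lambda=\big(\mathbb R_{\rm an},\ \exp,\ \Lambda|_{(2,\infty)}\big).$$

**Lemma 7.1.** *The function $\sigma(x)=\int_2^xe^{-\Lambda(t)}\,dt$ is translogarithmic.*

*Proof.* By (7.1), $\sigma'=2g'\cdot(\sigma'\circ g)$, so $\sigma=2\,\sigma\circ g$. As $\sigma$ is positive and increasing on $(2,\infty)$, it is unbounded. Also $\sigma=2^n\sigma\circ g_n\le2^ng_n$, and $g_n\sim\ell_n$. ∎

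*From now on $\mathcal U$ is a $(2^{\aleph_0})^+$-saturated elementary extension of $\mathcal R_\Lambda$.*

For positive infinite $s$, we apply §2 to the $\mathbb R_{\rm an}$-reduct of $\mathcal U$ with $s_n=g_n(s)$. Call an element **$s$-negligible** if it is $\prec s^{-n}$ for all $n$.

**Lemma 7.2.** *Suppose $u_k-\Lambda^{(k)}(s)$ is $s$-negligible for $k\le r+2$. Then:*

1. *$u_0-(s_1+\cdots+s_n)\preccurlyeq s_{n+1}$ for all $n$;*
2. *$u_1$ is a λ-limit;*
3. *$\mathbb Q[u_1,\ldots,u_{r+2}]=\mathbb Q[u_1,w_0,\ldots,w_r]$ for some ω-jet $(w_0,\ldots,w_r)$.*

*Proof.* Iterating (7.1) gives (1). Reading $\gamma_n,\lambda_n,\omega_n$ as functions of $s$, it also gives
$$\Lambda'=\lambda_n+\gamma_n\,\Lambda'\circ g_{n+1},\qquad \Omega=\omega_n+\gamma_n^2\,\Omega\circ g_{n+1}.$$
The first identity gives (2). Since $g_{n+1}'=\gamma_n$, the second gives
$$Q_{k,n}(\Omega,\ldots,\Omega^{(k)})=\gamma_n^{k+2}\,\Omega^{(k)}\circ g_{n+1}.$$
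Now $\Omega^{(k)}$ is $-2\Lambda^{(k+2)}$ plus an integer polynomial in $\Lambda',\ldots,\Lambda^{(k+1)}$. Let $w_k$ be the same expression in $u_1,\ldots,u_{k+2}$. Then $w_k-\Omega^{(k)}(s)$ is $s$-negligible. As $Q_{k,n}$ has finite coefficients and $\gamma_n\succ s^{-2}$, we get (3). ∎

Positive infinite elements $a,t$ have the same **level** if $g_m(a)\sim g_n(t)$ for some $m,n$. This is an equivalence relation. Note that we allow $m\neq n$.

**Lemma 7.3.** *If $a,t$ have the same level, then for every large $n$ there is $m$ such that $g_m(a)-g_n(t)$ is $g_n(t)$-negligible.*

*Proof.* If $a\sim t$, then $g(a)-g(t)\prec1$. Hence $g_2(a)-g_2(t)\prec1/g(t)$, which is $g_2(t)$-negligible. Apply this to iterates of $a$ and $t$. ∎

## 8. Independence of jets

*In §§8–9, definable closure and rank refer to $\mathbb R_{\rm an}$, and a "field" is an elementary substructure of the $\mathbb R_{\rm an}$-reduct of $\mathcal U$.*

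**Fact 8.1** ([DMM, §3]). *The value group of $K\langle y\rangle$ is the divisible hull of that of $K(y)$. In particular, $\dim_{\mathbb Q}(\Gamma_F/\Gamma_K)\le\operatorname{rk}(F|K)$ for fields $K\subseteq F$.*

Let $s^1,\ldots,s^l$ have distinct levels. Put $s^i_n=g_n(s^i)$ and $e^i_n=-v(s^i_n)$. Let $K_0$ be the field generated by all the $s^i_n$, and $\Gamma_0$ its value group. The $e^i_n$ lie in distinct archimedean classes, because $\log a\asymp\log b$ implies $g_2(a)\sim g_2(b)$. So they form a basis of $\Gamma_0$, and the $s^i_n$ are independent.

**Proposition 8.2.** *Suppose $u^i_k-\Lambda^{(k)}(s^i)$ is $s^i$-negligible for $1\le i\le l$ and $k<r_i$. Then the $u^i_k$ are independent over $K_0$, and the field they generate over $K_0$ has value group $\Gamma_0$.*

We first compare rates across levels. This uses the fact that the sets $\{k\,v\gamma_n: n\in\mathbb N\}$ are *jammed* in the sense of [Ge].

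**Lemma 8.3.** *Let $K\supseteq K_0$ have value group $\Gamma_0$, and let $y$ have rate $k$ over $K$ with respect to $s^i$. Then $K\langle y\rangle$ has value group $\Gamma_0$. If one of its elements has rate $k'$ over $K$ with respect to $s^j$, then $(k',j)=(k,i)$.*

*Proof.* Polynomials over $K$ are products of constants and factors $Y-a$ and $(Y-a)^2+b^2$. So the first assertion follows from Lemma 2.3 and Fact 8.1.

Let $f(y)$ be an element as in the second assertion. Then $\alpha=v(f'(y))$ lies in $\Gamma_0$, so $vf'=\alpha$ on an interval around $y$ with endpoints in $K$. For $a\in K$ in this interval, $v(f(y)-f(a))=\alpha+v(y-a)$. The elements $f(a)$ are all the points of $K$ in an interval around $f(y)$. By Lemma 2.3, the sequences
$$\beta_n=\alpha+k(e^i_0+\cdots+e^i_n),\qquad \beta'_n=k'(e^j_0+\cdots+e^j_n)$$
are therefore mutually cofinal. The first is bounded above by $\beta_n+(k+1)e^i_{n+1}$, and similarly for the second. Hence
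$$|\beta_n-\beta'_n|\le(k+1)e^i_{n+1}+(k'+1)e^j_{n+1}.$$
If $(k',j)\ne(k,i)$, then for large $n$ both $e^i_n$ and $e^j_n$ have nonzero coefficient in $\beta_n-\beta'_n$. This contradicts the inequality. ∎

*Proof of Proposition 8.2.* By appending exact derivatives, we may assume that all $r_i\ge3$.

We begin with the $u^i_0$. Fix $J\subseteq\{1,\ldots,l\}$. For $n\ge1$, put $\tilde s^i_n=u^i_0-(s^i_1+\cdots+s^i_{n-1})$ if $i\in J$, and $\tilde s^i_n=s^i_n$ otherwise. Then $\tilde s^i_n-s^i_n\preccurlyeq s^i_{n+1}$. Let $E_n$ be generated by the $\tilde s^i_n$ and the $s^i_k$ with $k<n$. These fields increase to $K_0\langle u^i_0:i\in J\rangle$. By Fact 8.1, $\Gamma_{E_n}$ is spanned by the $e^i_k$ with $k\le n$.

If $i\notin J$, then $u^i_0\notin E_n$, since $u^i_0-(s^i_1+\cdots+s^i_n)\sim s^i_{n+1}$. So the $u^i_0$ are independent over $K_0$, and adjoining them preserves $\Gamma_0$.

Suppose $z\in E_n$ is a λ-limit or an ω-limit with respect to some $s^i$, and let $\kappa=1$ or $2$ accordingly. Omitting the superscript $i$, we have
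$$z-\sum_{k<n}\gamma_k^\kappa-(\gamma_{n-1}/\tilde s_n)^\kappa\ \sim\ \gamma_{n+1}^\kappa.$$
The left side lies in $E_n$, but the value of the right side is not in $\Gamma_{E_n}$. Thus $K_0\langle u^1_0,\ldots,u^l_0\rangle$ has no such limits.

Next adjoin the ω-jets of Lemma 7.2, one level at a time and one entry at a time. By Lemmas 2.4 and 8.3, the following hold inductively. The entry $w^i_k$ has rate $k+2$ with respect to $s^i$ over the field constructed so far. Adjoining it preserves $\Gamma_0$, creates no λ-limit for any level, and creates no ω-limit for any other level.

Finally adjoin $u^1_1,\ldots,u^l_1$. By Lemma 8.3, each has rate $1$ over the preceding field, and $\Gamma_0$ is preserved. Every step was a proper extension, so Lemma 7.2(3) finishes the proof. ∎

## 9. Regular zeros

The **basic functions** are $\exp$, the $\Lambda^{(k)}$ on $(2,\infty)$, and the analytic functions on open sets that are definable in $\mathbb R_{\rm an}$. Let $\mathcal A_n$ consist of the functions on $\mathbb R^n$ obtained from constants and coordinates by repeatedly applying basic functions, with every composite defined on all of $\mathbb R^n$. These are rings of analytic functions, closed under partial derivatives and composition. The substitutions $x/\sqrt{1+x^2}$ and $2+x+\sqrt{1+x^2}$ show that they generate $\mathcal R_\Lambda$.

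For $f\in(\mathcal A_{m+n})^n$ and $p\in\mathcal U^m$, a **regular zero** of $f(p,\cdot)$ is a zero at which the Jacobian in the last $n$ variables is invertible.

**Proposition 9.1.** *With $f$ and $p$ as above:*

1. *for each regular zero $b$, the field $\mathbb R\langle p,b\rangle$ meets at most $m$ levels;*
2. *there are only finitely many regular zeros in $\mathcal U^n$.*

The proof takes up the rest of this section.

### 9.1. An inequality

Choose a basis $B$ of $\mathcal U$ for definable closure, and form the $\mathcal U$-vector space with basis $(db)_{b\in B}$. For $a=h(b_1,\ldots,b_n)$ with distinct $b_i\in B$ and $h$ definable in $\mathbb R_{\rm an}$, put $da=\sum_i\partial_ih(b)\,db_i$. This is well defined. It obeys the chain rule for definable $C^1$ functions on open sets, and it takes independent elements to linearly independent vectors. Put
$$\theta(y)=d\log y-\frac{dy}{y}\quad(y>0),\qquad \eta_k(a)=d\Lambda^{(k)}(a)-\Lambda^{(k+1)}(a)\,da\quad(a>2).$$
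The form $\eta_k(a)$ vanishes for finite $a$. The map $\theta$ is a homomorphism that vanishes when $y\asymp1$, so we also regard it as a $\mathbb Q$-linear function of $vy$.

For a field $F$, let
$$W_F=\{vy:\ 0<y\in F,\ \log y\in F\}.$$
This is a subspace of $\Gamma_F$, and $\log y\in F$ whenever $0<y\in F$ and $vy\in W_F$.

Fix $r\in\mathbb N$, and let $A\subseteq F$ be a finite set of positive infinite elements. Call $(F,A)$ **rigid over $p$** if $dF$ lies in the span of
$$dp_1,\ldots,dp_m,\qquad \theta(W_F),\qquad \eta_k(a)\quad(a\in A,\ k\le r).$$
Rigidity is preserved by taking composita, enlarging $A$, adjoining logarithms, and adjoining $\Lambda^{(k)}(a)$ for $a\in A$ and $k\le r$.

It is also preserved by replacing $a\in A$ with $g(a)$, provided $g(a)\in F$. Indeed, differentiating the first identity in (7.1) shows that $\eta_k(a)$ lies in the span of $\theta(a),\eta_0(g(a)),\ldots,\eta_k(g(a))$.

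**Lemma 9.2.** *Let $s^1,\ldots,s^l$ and $K_0$ be as in §8. Let $(F,A)$ be rigid over $p\in\mathcal U^m$, with $F\supseteq K_0$ of finite rank over $K_0$. Suppose that for each $a\in A$ there is $i$ such that $a-s^i$ is $s^i$-negligible. Then $F^*=F\langle\Lambda^{(k)}(a):a\in A,\ k\le r\rangle$ satisfies*
$$l+\dim(\Gamma_{F^*}/W_{F^*})\le m.$$

*Proof.* Put $\rho=\operatorname{rk}(F^*|K_0)$. For each $i$, list the elements of $A$ near $s^i$ as $z_0,z_1,\ldots$, repeating each $r+1$ times. The divided differences $u^i_k=k!\,\Lambda[z_0,\ldots,z_k]$ lie in $F^*$. By the mean value theorem for divided differences, $u^i_k=\Lambda^{(k)}(\xi)$ for some $\xi$ in the convex hull of these points. As $\Lambda^{(k+1)}$ is bounded, Proposition 8.2 applies to these $(r+1)|A|$ elements. With Fact 8.1 it gives
$$\rho\ge(r+1)|A|+\dim(\Gamma_{F^*}/\Gamma_0).$$

The span of $\theta(\Gamma_0)$ is generated by the forms $ds^i_{n+1}-ds^i_n/s^i_n$. Modulo these forms, the span of $dF^*$ has dimension $l+\rho$. Rigidity gives
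$$l+\rho\le m+\dim(W_{F^*}/\Gamma_0)+(r+1)|A|.$$
Combine the two inequalities. ∎

**Corollary 9.3.** *If $(F,A)$ is rigid over $p\in\mathcal U^m$ and $F$ has finite rank, then $F$ meets at most $m$ levels.*

*Proof.* Any finite set of positive infinite elements of $F$ may be added to $A$. Let $t^1,\ldots,t^l\in A$ represent the levels of $A$, and put $s^i=g_n(t^i)$ with $n$ large. Adjoin all $g$-iterates of the $t^i$ and finitely many $g$-iterates of each $a\in A$. Replace each $a$ by the iterate given by Lemma 7.3. Now Lemma 9.2 gives $l\le m$. ∎

*Proof of Proposition 9.1(1).* Let $X_b$ be the finite set of values at $(p,b)$ of the coordinates and of all functions occurring in a construction of $f$. Put $F_b=\mathbb R\langle X_b\rangle$, and let $A_b$ be the set of positive infinite elements of $X_b$. Let $r$ bound the orders of the derivatives of $\Lambda$ that occur.

Work modulo the span in the definition of rigidity. There the chain rule holds at every step of the construction. So each function $h$ that occurs satisfies
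$$d\big(h(p,b)\big)\equiv\sum_i\frac{\partial h}{\partial x_i}(p,b)\,db_i.$$
Since $b$ is a regular zero of $f(p,\cdot)$, all $db_i\equiv0$, and hence $dX_b\equiv0$. Thus $(F_b,A_b)$ is rigid over $p$, and Corollary 9.3 applies. ∎

### 9.2. Finiteness

*Proof of Proposition 9.1(2).* Suppose there are infinitely many regular zeros. We obtain incompatible upper and lower bounds on the size of a value group.

Applying Corollary 9.3 to composita shows that the fields $F_b$ together meet at most $m$ levels. Let $t^1,\ldots,t^l$ represent these. Take a sequence $(b_i)_{i\in\mathbb Q}$ of distinct regular zeros that is indiscernible over $p,t^1,\ldots,t^l$ in the language of $\mathcal R_\Lambda$. Put $s^j=g_n(t^j)$ with $n$ large, and form $K_0$.

*Upper bound.* By Lemma 7.3 and indiscernibility, a number of applications of $g$ that does not depend on $i$ moves each element of $A_{b_i}$ negligibly close to some $s^j$. Apply Lemma 9.2 over the parameters $(p,s^1,\ldots,s^l)$. It yields an integer $C$ such that any $N\geq 1$ terms of the sequence lie in a field $E_0\supseteq K_0$ with
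$$\operatorname{rk}(E_0|K_0)\le CN,\qquad \dim(\Gamma_{E_0}/W_{E_0})\le m.$$
Let $E_{k+1}$ be generated by $E_k$ and the logarithms of its positive elements. Since $\Gamma_{E_k}\subseteq W_{E_{k+1}}$, Fact 8.1 gives
$$\dim(\Gamma_{E_{k+1}}/W_{E_{k+1}})\le\operatorname{rk}(E_{k+1}|E_k)\le\dim(\Gamma_{E_k}/W_{E_k}).$$
All these numbers are therefore at most $m$, and
$$\dim(\Gamma_{E_C}/\Gamma_0)\le CN+Cm.\tag{9.1}$$

*Lower bound.* Let $(y_i)$ be a nonconstant indiscernible sequence of elements, and let $j<I<j'$, where $I$ is an open interval of indices. We claim that one of $i\mapsto v(y_i-y_j)$ and $i\mapsto v(y_i-y_{j'})$ is injective on $I$. Otherwise, by indiscernibility, all differences of distinct terms have the same value. But $(y_i-y_j)/(y_{j'}-y_j)$ has the same real standard part for all $i\in I$. So $y_i-y_{i'}\prec y_{j'}-y_j$ for $i,i'\in I$, a contradiction.

Let $y^0_i$ be a nonconstant coordinate of $b_i$. By the claim we can choose open intervals $I_0\supset\cdots\supset I_{C+1}$ and indices $j_k\in I_k\setminus I_{k+1}$, and define
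$$\delta^k_i=|y^k_i-y^k_{j_k}|,\qquad y^{k+1}_i=\log\delta^k_i\qquad(i\in I_{k+1},\ k\le C),$$
so that $i\mapsto v\delta^k_i$ is injective on $I_{k+1}$. In particular, all differences of distinct terms of $(y^{k+1}_i)$ are infinite.

Take distinct $i,i'\in I_{C+1}$, and put $\Delta_k=y^k_i-y^k_{i'}$. For $1\le k\le C$, the elements $\delta^k_i,\delta^k_{i'}$ are infinite and have different values. If $M$ is the larger one, then $\Delta_k\asymp M$ and $|\Delta_{k+1}|\le\log M$. Hence
$$\Delta_1\succ\Delta_2\succ\cdots\succ\Delta_{C+1}\succ1.\tag{9.2}$$

It follows that the $v\delta^k_i$, for $k\le C$ and $i\in I_{C+1}$, are linearly independent modulo $\Gamma_0$. Indeed, take a nontrivial integer relation and an index $i$ occurring in it. By indiscernibility, the relation persists when $i$ is moved to a nearby $i'$. Subtracting gives $\sum_kq_k(v\delta^k_i-v\delta^k_{i'})=0$ with some $q_k\ne0$. Then $\sum_kq_k\Delta_{k+1}$ is finite, contrary to (9.2).

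Apply (9.1) to $N$ indices from $I_{C+1}$ together with $j_0,\ldots,j_C$. For those $N$ indices $i$ we have $\delta^k_i\in E_k$. So
$$(C+1)N\le C(N+C+1)+Cm,$$
which fails for large $N$. ∎

## 10. One antiderivative too many

**Theorem 10.1.** *The structure $\mathcal R_\Lambda$ is o-minimal and levelled, and hence exponentially bounded. Its expansion by an antiderivative of $e^{-\Lambda}$ is not exponentially bounded. In particular, $\mathcal P(\mathcal R_\Lambda)$ is not exponentially bounded.*

We prove the theorem at the end of the section. A **zero set** is the zero set of a function in some $\mathcal A_n$. Wilkie's theorem of the complement, applied to projections of zero sets, reads as follows.

**Fact 10.2** ([W2, Theorem 1.8]). *Suppose that for each $f\in\mathcal A_{m+n}$ the number of connected components of $\{x\in\mathbb R^n:f(p,x)=0\}$ is bounded independently of $p\in\mathbb R^m$. Then $\mathcal R_\Lambda$ is o-minimal, and every definable set is obtained from zero sets by finite unions, finite intersections, coordinate projections and closures.*

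For $f\in\mathcal A_{m+n}$, $t>0$ and an $n$-tuple $c$, we use the function
$$H(x)=t\,f(p,x)^2+|x-c|^2.$$
Its critical points are the solutions of
$$x+\tfrac t2\nabla_x\big(f(p,x)^2\big)=c.\tag{10.1}$$

**Lemma 10.3.** *The hypothesis of Fact 10.2 holds.*

*Proof.* By Proposition 9.1(2) and saturation, the number of regular solutions of (10.1) has a bound independent of $(p,t,c)$.

Let $z_1,\ldots,z_N$ lie in distinct components of the zero set of $f(p,\cdot)$, with all $|z_i|<R$. As $t\to\infty$, the compact sets $\{tf^2+|x|^2\le R^2\}$ decrease to a subset of that zero set. So for large $t$ the $z_i$ lie in distinct components of $\{tf^2+|x|^2<R^2\}$. For small $c$, the function $H$ has a local minimum in each of these components. By Sard's theorem we can choose $c$ so that all solutions of (10.1) are regular. This bounds $N$. ∎

*From here on, definable closure and elementary substructures refer to the o-minimal structure $\mathcal R_\Lambda$. We let $K$ range over elementary substructures of $\mathcal U$ of cardinality $2^{\aleph_0}$.*

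Let $\mathcal O_K$ be the convex hull of $K$, with maximal ideal $\mathfrak m_K$. A level that meets $\mathcal O_K$ is contained in it. By [DL, 2.12] there is an elementary substructure $K'$ with $K\subseteq K'\subseteq\mathcal O_K$ and $\mathcal O_K=K'+\mathfrak m_K$. This gives a standard part map $\operatorname{st}_K:\mathcal O_K\to K'$. For $b\in\mathcal O_K^n$, $a=\operatorname{st}_Kb$ and $p\in K^m$, we have:

- (S1) if $b$ lies in a $K$-definable set, then $a$ lies in its closure;
- (S2) every level met by $\mathbb R(p,a)$ is met by $\mathbb R(p,b)$.

For (S1), the distance from $a$ to the set lies in $K'\cap\mathfrak m_K=\{0\}$. For (S2), a real polynomial $P$ with $P(p,a)\ne0$ satisfies $P(p,a)\sim P(p,b)$.

We identify a definable $Y\subseteq\mathbb R^n$ with its interpretation in $\mathcal U$. Call $Y$ **good** if the following holds for all $K$, $m$ and $p\in K^m$. Whenever a set $S$, semialgebraic over $\mathbb R(p)$, meets $Y$, there is $a\in Y\cap S$ such that $\mathbb R(p,a)\cap\mathcal O_K$ meets at most $m$ levels.

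**Proposition 10.4.** *Every definable set is good.*

*Proof.* Finite unions, coordinate projections and permutations, and intersections with real semialgebraic sets clearly preserve goodness.

*Zero sets are good.* If $Y$ is a zero set, then $Y\cap S$ is a projection of the zero set of some $f(p,\cdot)$ with $f\in\mathcal A_{m+n}$. It suffices to find a suitable zero of this function. It has a zero $a_0\in K^n$.

Choose $t_0,\ldots,t_n$ with $t_i>K\langle t_0,\ldots,t_{i-1}\rangle$. These have $n+1$ distinct levels, all outside $\mathcal O_K$. Put $t=t_0$ and $c=(1/t_1,\ldots,1/t_n)$, and let $b$ minimize $H$. The critical values of the left side of (10.1) form a $K\langle t_0\rangle$-definable set with empty interior, and $c$ is independent over $K\langle t_0\rangle$. So $b$ is a regular solution of (10.1).

By Proposition 9.1(1), $\mathbb R(p,t,c,b)$ meets at most $m+n+1$ levels, hence at most $m$ inside $\mathcal O_K$. From $H(b)\le|a_0-c|^2$ we get $b\in\mathcal O_K^n$ and $f(p,b)\in\mathfrak m_K$. By (S1), applied to the graph of $f(p,\cdot)$, the point $\operatorname{st}_Kb$ is a zero. By (S2) it is suitable.

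*The closure of a good set $Y$ is good.* Suppose $S$ meets $\overline Y$. We may assume $S=\{P=0,\ P_1>0,\ldots,P_k>0\}$, with polynomials over $\mathbb R[p]$. Take $t_1>K$ and $t_2>K_1=K\langle t_1\rangle$. The open set
$$S'=\{\,|x|<t_1,\ \ |P|<1/t_2,\ \ P_1>1/t_1,\ \ldots,\ P_k>1/t_1\,\}$$
contains the $K$-points of $S\cap\overline Y$, so it meets $Y$.

Use goodness of $Y$ over $K_1\langle t_2\rangle$ with parameters $(p,t_1,t_2)$. Two of the at most $m+2$ resulting levels are those of $t_1$ and $t_2$. So we obtain $b\in Y\cap S'$ such that $\mathbb R(p,b)\cap\mathcal O_K$ meets at most $m$ levels. Then $\operatorname{st}_{K_1}b$ lies in $\overline Y\cap S$ and is suitable by (S2).

*Conclusion.* Let $\mathcal C$ be the class generated from zero sets by closure and the operations in the first paragraph. Its members are good.

As in [BS], $\mathcal C$ is closed under products, by induction on the total length of the two constructions. If either construction ends with an operation other than closure, move that operation outside the product. Otherwise each factor is a closure or a zero set. Then use that $\overline Y\times\overline{Y'}=\overline{Y\times Y'}$, that zero sets are closed, and that a product of zero sets is a zero set.

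Intersecting a product with a diagonal and projecting shows that $\mathcal C$ is closed under finite intersections. By Fact 10.2 it contains every definable set. ∎

*Proof of Theorem 10.1.* O-minimality follows from Lemma 10.3 and Fact 10.2.

Let $f$ be definable with $f\to+\infty$, and let $p\in\mathcal U$ be positive infinite. Apply Proposition 10.4 to the graph of $f$, with $K=\mathbb R\langle p\rangle$ and $S=\{p\}\times\mathcal U$. It shows that $p$ and $f(p)$ have the same level, so $\log_mf(p)\sim\log_np$ for some $m,n$. By o-minimality, the same relation holds for the germs. Thus $\mathcal R_\Lambda$ is levelled.

Finally, the antiderivative $\sigma$ of $e^{-\Lambda}$ is definable in $\mathcal P(\mathcal R_\Lambda)$. By Lemma 7.1, its inverse eventually exceeds every iterate of $\exp$. ∎
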